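# Steady Navier–Stokes flows past an obstacle: non-uniqueness and lift on symmetric bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the steady flow of a viscous incompressible fluid past a fixed three-dimensional body need not be unique. The incoming stream is uniform, the fluid adheres to the body, and there is no external force. For every $N$ we construct a smooth mirror-symmetric body, diffeomorphic to a ball, that admits $N$ steady flows with distinct positive lifts at the same Reynolds number. This holds in the whole space and in every sufficiently large cube. We first study two thin porous rings in tandem, where the lift of the second ring displaces the wake of the first by a logarithmically large amount and makes the curve of solutions fold. We then replace the porous medium by a solid obstacle.

## 1. Introduction

Let $K\subset\mathbb R^3$ be a fixed body placed in a stream of velocity $e=(1,0,0)$. The steady motions of a fluid with viscosity $\nu>0$ solve
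$$
-\nu\Delta u+(u\cdot\nabla)u+\nabla p=0,\quad \nabla\cdot u=0\ \text{ in }Q\setminus K,\qquad u=0\ \text{ on }\partial K,\qquad u=e\ \text{ on }\partial Q. \tag{1.1}
$$
Here $Q$ is either a cube $(-L,L)^3$ or $\mathbb R^3$. In the latter case the last condition means $u\to e$ at infinity. Leray [17] proved existence for every $\nu$, and the solution is unique for large $\nu$; see Finn [8] and Galdi [11].

Uniqueness has a direct mechanical consequence: if $K$ is symmetric about a horizontal plane, a unique solution is symmetric and exerts no lift. This motivated the explicit uniqueness thresholds of Gazzola and Sperone [13] and the solenoidal extensions of Fragalà, Gazzola and Sperone [9]; see also [14]. These works give necessary conditions for a symmetric body to experience lift. They leave open whether it ever does.

Experiments and computations indicate that it does. However, the rigorous examples of steady non-uniqueness known to us are driven in other ways. They use moving walls or body forces, as in Velte [18], Yudovich [19] and the computer-assisted proof [2], or a flux through the obstacle, as in Hamel's planar solutions and their extension [15]. For (1.1) in $\mathbb R^3$, Galdi obtained generic properties of the solution set [10] and a bifurcation theorem under spectral hypotheses [12]. To our knowledge, no body was known for which (1.1) has two solutions.

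We construct bodies with arbitrarily many solutions and show that lift does appear on a symmetric body. Several tools are borrowed. The function space is that of [10], and the continuation theorem is due to Dancer and Buffoni–Toland [4, 6]. The passage from porous media to particles follows Cioranescu–Murat [5] and Allaire [1]; see [16] for particles of varying shapes. Transferring nondegenerate solutions to a singularly perturbed domain is an idea of Dancer [7]. The new ingredient is the interaction between a wake and a lifting ring, together with its analysis at small viscosity.

Section 2 describes the strategy and states the result. Section 3 gives the functional setting. The two rings are studied without viscosity in Section 4 and with small viscosity in Section 5. Multiple flows through a porous medium are found in Section 6, and the solid obstacle is built in Section 7. Section 8 completes the proof.

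## 2. The construction at a glance

### 2.1. Setting and strategy

We write $\xi=(x,y,z)$ and call a set *symmetric* if it is invariant under $z\mapsto-z$. The lift of a solution of (1.1) is
$$
\mathcal L(u)=-e_z\cdot\int_{\partial K}\big[\nu(\nabla u+\nabla u^T)-pI\big]\hat n,
$$
where $\hat n$ points into $K$. As an intermediate model we use the Navier–Stokes–Brinkman system
$$
-\nu\Delta u+(u\cdot\nabla)u+\nabla p=-Mu,\quad\nabla\cdot u=0\ \text{ in }\mathbb R^3,\qquad u\to e\ \text{ at infinity}. \tag{2.1}
$$
The *porous medium* $M$ is a smooth, compactly supported field of nonnegative symmetric matrices.

**Step 1.** We let $M$ consist of two coaxial rings of thickness $\ell$. The first sheds a thin wake. The second exerts a radial force, which is weaker when it lies in that wake. This force shifts the wake by an amount proportional to $\ell\log(1/\ell)$, so a small relative change in the force moves the wake by many times its width (Proposition 4.1).

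**Step 2.** We prove the same for small $\nu$, together with a bound that keeps the velocity close to $e$ (Proposition 5.1).

**Step 3.** Varying the radius of the first ring, we find a fold in the curve of solutions. Distant copies of the rings then give a symmetric medium with many different lifts (Proposition 6.3).

**Step 4.** We approximate this medium by a cloud of solid particles, which we join by thin wires (Proposition 7.1).

### 2.2. Main result

A solution is *nondegenerate* if the linearized problem has only the zero solution; see Section 3.

**Theorem 2.1.** *For every $N\ge1$ there exist a symmetric compact set $K\subset\mathbb R^3$, with smooth boundary and diffeomorphic to a closed ball, and a nonempty open interval $J\subset(0,\infty)$, such that the following holds for every $\nu\in J$.*

*(i) For $Q=\mathbb R^3$, problem (1.1) has smooth nondegenerate solutions $u^1,\dots,u^N$ with finite Dirichlet integral and*
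$$
0<\mathcal L(u^1)<\dots<\mathcal L(u^N). \tag{2.2}
$$

*(ii) For every sufficiently large $L$, problem (1.1) with $Q=(-L,L)^3$ has weak solutions satisfying (2.2).*

*In both cases the mirror images of these flows are $N$ further solutions, with the opposite lifts.*

**Remark 2.2.** Part (ii) is in the geometric setting of [9], with a constant boundary datum. Hence the smallness assumption in [9, Proposition 2.1] cannot be dropped, either for uniqueness or for the absence of lift.

**Remark 2.3.** The body has an intricate shape and the Reynolds number is not explicit. We make no claim about convex bodies, planar flows, or the dynamical stability of the solutions.

## 3. A common setting for obstacles and porous media

In this section constants may depend on $\nu$. We write $u=e+v$ and set
$$
V=\{v\in L^6(\mathbb R^3):\nabla v\in L^2,\ \nabla\cdot v=0\},\qquad X=\{v\in V:\partial_xv\in V'\}.
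$$
By the Fourier transform, the Oseen operator $\mathcal O=-\nu\Delta+\partial_x$ is an isomorphism from $X$ to $V'$, and $\langle\partial_xv,v\rangle=0$ on $X$. Moreover,
$$
\|v\|_4\le C\big\||k_1|^{1/4}|(k_2,k_3)|^{1/2}\hat v\big\|_2\le C\|\partial_xv\|_{V'}^{1/4}\|\nabla v\|_2^{3/4}. \tag{3.1}
$$
This follows from the embeddings of $\dot H^{1/4}(\mathbb R)$ and $\dot H^{1/2}(\mathbb R^2)$ in $L^4$ and Hölder's inequality. The embedding $X\subset L^4_{\rm loc}$ is compact. Hence, for fixed $v\in L^4$, the map $w\mapsto v\otimes w$ is compact from $X$ to $L^2$.

A *configuration* is a pair $(K,M)$, where $M$ is a porous medium and $K$ is a smooth compact set, possibly empty, with connected complement. Let $V_K=\{v\in V:v=0\text{ on }K\}$. Smooth solenoidal fields with compact support in $\mathbb R^3\setminus K$ are dense in $V_K$ [11, Chapter III].

Suppose that $K$ and $\operatorname{supp}M$ lie in $\{|\xi|<R\}$. Take a radial cutoff $\zeta$ equal to $0$ for $|\xi|\le R$ and to $1$ for $|\xi|\ge2R$. Let $\mathcal B$ be the Bogovskii operator of the annulus between these spheres, and put
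$$
\Pi\varphi=\zeta\varphi-\mathcal B(\nabla\zeta\cdot\varphi).
$$
Then $\Pi:V\to V_K$ is bounded, and $\varphi-\Pi\varphi$ is supported in $\{|\xi|\le2R\}$.

**Lemma 3.1.** *For each tensor field $G\in L^2$ there is a unique $v=SG\in X$ with $v=-e$ on $K$ and*
$$
\langle\mathcal Ov,\varphi\rangle+\int M(e+v)\cdot\varphi=\int G:\nabla\varphi\qquad\forall\varphi\in V_K. \tag{3.2}
$$
*It satisfies $\|v\|_X\le C(1+\|G\|_2)$, where $C$ depends only on $\nu$, $R$ and $\|M\|_\infty$.*

**Proof.** Subtract a fixed compactly supported solenoidal field equal to $-e$ for $|\xi|\le R$. Galerkin's method gives $v\in V$ with $\|\nabla v\|_2\le C(1+\|G\|_2)$ that satisfies (3.2) for compactly supported test fields.

For any solenoidal $\varphi\in C_c^\infty(\mathbb R^3)$, estimate $\int\partial_xv\cdot\Pi\varphi$ by the equation and $\int\partial_xv\cdot(\varphi-\Pi\varphi)$ by the Cauchy–Schwarz inequality. This bounds $\partial_xv$ in $V'$, and (3.2) extends by density. Testing with the difference of two solutions proves uniqueness. ∎

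The map $S$ is affine, and we denote its linear part by $S^0$. A *flow* is a solution $v\in L^4$ of $v=S(v\otimes v)$. It is *nondegenerate* if $w=S^0(v\otimes w+w\otimes v)$ has only the solution $w=0$ in $L^4$. Flows for $(K,0)$ solve (1.1) in $\mathbb R^3$, and flows for $(\emptyset,M)$ solve (2.1).

If $\varphi_z\in C_c^\infty$ is solenoidal and equals $e_z$ for $|\xi|\le R$, the lift is
$$
\mathcal L=-\langle\mathcal Ov+\nabla\cdot(v\otimes v),\varphi_z\rangle. \tag{3.3}
$$
For a porous medium this equals $\int Mu\cdot e_z$.

We say that configurations *converge* if they lie in a fixed ball, their media are uniformly bounded, and $S_nG\rightharpoonup SG$ in $X$ for every $G\in L^2$.

**Lemma 3.2.** *Let $(K_n,M_n)$ converge to $(K,M)$, and let $v$ be a nondegenerate flow for $(K,M)$. For large $n$ there are nondegenerate flows $v_n$ for $(K_n,M_n)$ such that $v_n\to v$ in $L^4$ and the lifts converge.*

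**Proof.** Let $w_n=S_nG-SG$, so that $w_n\to0$ in $L^4_{\rm loc}$. Test the difference of the two equations with $\Pi w_n$. Since $\langle\partial_xw_n,w_n\rangle=0$ and $w_n-\Pi w_n\to0$ in $L^2$, we obtain $\int\zeta|\nabla w_n|^2\to0$. Applying (3.1) to $\Pi w_n$ shows that $S_nG\to SG$ strongly in $L^4$. The same then holds for the linear parts.

Put $Tw=v\otimes w+w\otimes v$. The square of $S_n^0T$ is compact on $L^4$, so the Fredholm alternative applies to $I-S_n^0T$. We claim that these operators have uniformly bounded inverses for large $n$.

Otherwise, along a subsequence, there are $w_n$ with $\|w_n\|_4=1$ and $w_n-\tilde w_n\to0$ in $L^4$, where $\tilde w_n=S_n^0Tw_n$. We may assume that $\tilde w_n\rightharpoonup w$ in $X$. Compactness gives $Tw_n\to Tw$ in $L^2$, so $\tilde w_n\to S^0Tw$ in $L^4$. Thus $w=S^0Tw$ and $\|w\|_4=1$, a contradiction.

The contraction principle now solves
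$$
(I-S_n^0T)w=(S_n-S)(v\otimes v)+S_n^0(w\otimes w)
$$
with $\|w\|_4\to0$. The flows $v_n=v+w$ are nondegenerate by the uniform bound on the inverses. They converge weakly in $X$, so (3.3) passes to the limit. ∎

For porous media, flows are the zeros of the polynomial map
$$
\mathcal N(v,M)=\mathcal Ov+\nabla\cdot(v\otimes v)+M(e+v)\in V'.
$$
Its derivative $\partial_v\mathcal N$ is a compact perturbation of $\mathcal O$, and is invertible exactly at nondegenerate flows.

We use the following standard consequences of interior regularity for the Stokes system [11]. A flow and its pressure $p=(-\Delta)^{-1}\nabla\cdot(\nabla\cdot(v\otimes v)+Mu)\in H^1$ are smooth and tend to zero at infinity with all their derivatives. They are real-analytic outside $\operatorname{supp}M$. Bounds for $\|v\|_X$ and $\|M\|_\infty$ give a bound for $\|\nabla v\|_\infty$.

**Lemma 3.3.** *Let $M_n\to M$ uniformly, with supports in a fixed ball, and let $\mathcal N(v_n,M_n)=0$. If $M_n\ge0$, then $(v_n)$ is bounded in $X$. Whenever $(v_n)$ is bounded in $X$, a subsequence converges in $X$ and in $L^\infty$.*

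**Proof.** Every zero of $\mathcal N$ satisfies $\nu\|\nabla v\|_2^2=-\int M(e+v)\cdot v$. If $M\geq0$, this bounds $\|\nabla v\|_2$. The equation and (3.1) then give $\|v\|_X\le C(1+\|v\|_X^{1/2})$.

A weak limit in $X$ is again a zero, so the energy identity gives strong convergence of the gradients. Convergence follows in $L^4$ by (3.1), in $X$ by the equation, and in $L^\infty$ by the gradient bound. ∎

Finally we specify the media that will be realized by solid particles. Fix a prolate spheroid whose Stokes resistance matrix, at unit viscosity, is not scalar. A slender one will do, by Oberbeck's classical formulas. We call $M$ *admissible* if
$$
M=\sum_{j}\rho_j\mathsf R_j\quad\text{(finite sum)},\qquad 0\le\rho_j\in C_c^\infty(\mathbb R^3), \tag{3.4}
$$
where the $\mathsf R_j$ are the resistance matrices of rotated copies of this spheroid. Sums, positive multiples, translates and reflections of admissible media are admissible.

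Rotations act irreducibly on traceless symmetric matrices. Hence the rotated resistance matrices span all symmetric matrices, and their average is a positive multiple of $I$. So $I$ is interior to the cone generated by finitely many of them. We can therefore fix $\kappa\in(0,\frac12]$ such that $\rho A$ is admissible whenever $0\le\rho\in C_c^\infty$ and $A$ is a smooth symmetric field with operator norm $\|A-I\|\le\kappa$ on $\operatorname{supp}\rho$.

## 4. Inviscid flow through two porous rings

### 4.1. The rings

In this section and the next, vector fields are axisymmetric without swirl: $u=u_1e+u_2e_r$, with components depending on $P=(x,r)$, $r=\sqrt{y^2+z^2}$. The symbol $\iint$ denotes integration in $dx\,dr$. Norms without a specified domain are taken in $\mathbb R^3$.

Fix a smooth radial function $\chi$ on $\mathbb R^2$ with integral one, positive in the open unit disc and zero outside it. For small $\varepsilon>0$ put
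$$
\ell=\exp(-\varepsilon^{-6}),\qquad \lambda=\frac{\kappa\varepsilon^3}{2\pi}\,\ell\log\frac1\ell=\frac{\kappa\ell}{2\pi\varepsilon^3}.
$$
For $|\tau|\le1/8$ let $P_1=(x_1,r_1)=(-1,\sqrt{1-2\tau})$ and $P_2=(x_2,r_2)=(0,1)$. Let $D_i$ be the closed disc with center $P_i$ and radius $\ell$, and set
$$
m_i(P)=\ell^{-1}\chi\big((P-P_i)/\ell\big),\qquad d_i(P)=\ell+|P-P_i|.
$$
For $t\in[0,1]$ we consider the admissible medium
$$
M_{t,\tau}=t\Big[\varepsilon^2m_1I+\varepsilon^3m_2\big(I+\kappa(e\otimes e_r+e_r\otimes e)\big)\Big],\qquad f=-M_{t,\tau}u. \tag{4.1}
$$
In Sections 4–6 the positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $\chi$ and $\kappa$. We take $\varepsilon$ small in terms of these constants.

The stream function $\psi$ is defined by $\psi_r=ru_1$, $\psi_x=-ru_2$ and $\psi(x,0)=0$. We also set
$$
\omega=\partial_xu_2-\partial_ru_1,\qquad B=p+\tfrac12(|u|^2-1),\qquad s=\psi(P_2)-\psi(P_1).
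$$
The number $s$ measures the position of the second ring relative to the wake of the first.

### 4.2. An elliptic system for the pressure and the slope

Suppose that $\|v\|_\infty\le\eta\le1/10$. As is classical for steady inviscid flows, we take the pressure and the slope $\sigma=u_2/u_1$ as unknowns, and define
$$
W=-p\,e+\sigma e_r.
$$
By incompressibility, $(u\cdot\nabla)u=u_1^2(-\sigma_r-\sigma/r,\ \sigma_x-\sigma^2/r)$. An equation $(u\cdot\nabla)u+\nabla p=g$ therefore becomes
$$
\begin{aligned}
h_1&:=p_x-\sigma_r-\sigma/r=g_1+(u_1^2-1)(\sigma_r+\sigma/r),\\
h_2&:=p_r+\sigma_x=g_2-(u_1^2-1)\sigma_x+u_1u_2\,\sigma/r.
\end{aligned}
$$
Thus $h=g+\mathcal A\nabla W$ with $|\mathcal A|\le C\|v\|_\infty$.

We have $\nabla\cdot W=-h_1$ and $\operatorname{curl}W=h_2\,e\times e_r$. If $W\in L^6$ and $\nabla W\in L^2$, it follows that
$$
W=\mathcal Gh:=\nabla(-\Delta)^{-1}h_1+\operatorname{curl}(-\Delta)^{-1}(h_2\,e\times e_r).
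$$
The operator $\nabla\mathcal G$ is of Calderón–Zygmund type. We fix the absolute constant $\eta$ so small that $\mathcal A\nabla\mathcal G$ has norm at most $1/2$ on $L^q$ for $6/5\le q\le4$. For $g\in L^2\cap L^q$, the Neumann series gives
$$
\|h\|_q+\|\nabla W\|_q\le C\|g\|_q,\qquad\|h-g\|_q\le C\|v\|_\infty\|g\|_q. \tag{4.2}
$$

The kernel of $\mathcal G$ is bounded by $C|\xi-\xi'|^{-2}$. Integration in the azimuthal angle gives
$$
\int_0^{2\pi}\frac{r'\,d\vartheta'}{|\xi-\xi'|^{2}}\le\frac{2\pi}{|P-P'|}. \tag{4.3}
$$
Splitting the integral at $|P-P'|=\ell$ and $|P-P'|=1/4$, Hölder's inequality yields
$$
\sup_{r\ge1/2}|\mathcal Gh|\le C[h],\qquad[h]:=\ell^{1/2}\|h\|_4+\ell^{-2/3}\|h\|_{6/5}. \tag{4.4}
$$
Let $U_i$ be the planar disc $\{|P-P_i|\le1/4\}$. The Hardy–Littlewood–Sobolev inequalities in three and two dimensions give
$$
\|\mathcal Gh\|_2+\|\mathcal Gh\|_{L^3(U_i)}\le C\|h\|_{6/5}. \tag{4.5}
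$$
Note that $[m_i]\le C$.

### 4.3. The position of the wake

**Proposition 4.1.** *Let $u,p\in W^{1,4}_{\rm loc}(\mathbb R^3)$ be axisymmetric and solve $(u\cdot\nabla)u+\nabla p=f$, $\nabla\cdot u=0$, with $f$ as in (4.1). Assume that*
$$
\|v\|_\infty\le\eta,\qquad W\in L^6,\qquad\nabla W\in L^2,\qquad B=0\ \text{ for }x<-2.
$$
*Then $\|v\|_\infty\le C\varepsilon^2$. If $t=1$, then $|\tau-s|\le2\lambda$ and*
$$
|s|\ge4\ell\ \Longrightarrow\ |\tau-s-\lambda|\le C\ell,\qquad\quad s=0\ \Longrightarrow\ \tau\le\lambda-c\ell/\varepsilon.
$$

**Proof.** *1) The wake.* The functions $(x,\psi)$ are $C^1$ coordinates for $r>0$, and the streamlines are graphs with slope at most $1/9$. Along them,
$$
\frac{dB}{dx}=-\frac{M_{t,\tau}u\cdot u}{u_1}. \tag{4.6}
$$
Let $\Sigma$ be the union of the streamlines meeting $D_1\cup D_2$. Since $|\psi-r^2/2|\le\eta r^2/2$, it lies in $\{3/4<r<3/2\}$. In this strip $\psi_r>1/2$ and $|\nabla\psi|<2$. Hence $\psi(\Sigma)$ and the vertical sections of $\Sigma$ have measure at most $C\ell$. By (4.6), $B=0$ outside $\Sigma$ and $-C\varepsilon^2\le B\le0$ in $\Sigma$.

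The identity $u_1^2(1+\sigma^2)=1+2B-2p$ gives
$$
|v|\le C(|B|+|W|),\qquad u_1=1+B+O(|W|+B^2). \tag{4.7}
$$
By (4.2), (4.4) and (4.5), we have $|W|\le C\varepsilon^2$ for $r\ge1/2$, and
$$
\|W\|_2+\|W\|_{L^3(U_i)}\le C\varepsilon^2\ell^{2/3}. \tag{4.8}
$$
For $r<3/4$ we have $0=B_r=-u_1\omega$, so $v$ is harmonic there. The mean value property, (4.7) and (4.8) bound $v$ for $r\le1/2$. Altogether $\|v\|_\infty\le C\varepsilon^2$.

From now on $t=1$. The second estimate in (4.2) gives $[h-f]\le C\varepsilon^4$, so $W=\mathcal Gf+O(\varepsilon^4)$ for $r\ge1/2$. Using (4.3), in that region we obtain
$$
W=-\varepsilon^2\nabla(-\Delta)^{-1}m_1+O\Big(\frac{\varepsilon^3\ell}{d_2}+\varepsilon^4\Big),\qquad
|W|\le C\Big(\frac{\varepsilon^2\ell}{d_1}+\frac{\varepsilon^3\ell}{d_2}+\varepsilon^4\Big). \tag{4.9}
$$

*2) The radial forces.* The kernel of $\nabla(-\Delta)^{-1}$ is odd, and $e_r$ is Lipschitz on the first ring. Symmetrizing the double integral, we find
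$$
\Big|\int_{\mathbb R^3} m_1\,e_r\cdot\nabla(-\Delta)^{-1}m_1\Big|\le C\int_{\mathbb R^3}\int_{\mathbb R^3}\frac{m_1(\xi)m_1(\xi')}{|\xi-\xi'|}\le C\ell^2\log\frac1\ell.
$$
On $D_1$ we have $f_2=-\varepsilon^2m_1(\sigma+O(\varepsilon^4))$. Therefore (4.9) gives
$$
\iint_{D_1}f_2\,r=O(\varepsilon^6\ell). \tag{4.10}
$$
On $D_2$ we have $|W|\le C\varepsilon^3$ and $f_2=-\varepsilon^3m_2(\kappa u_1+u_2)$. By (4.7),
$$
\iint_{D_2}f_2\,r=-\kappa\varepsilon^3\ell(1+\bar B)+O(\varepsilon^6\ell),\qquad\bar B:=\ell^{-1}\iint m_2B. \tag{4.11}
$$

If $|s|\ge4\ell$, no streamline meets both discs, so only the second ring contributes to $B$ on $D_2$. If $s=0$, every streamline passing within $\ell/10$ of $P_2$ stays within $\ell/2$ of $P_1$ for $|x+1|\le\ell/10$. There $m_1\ge c/\ell$. Since $B\le0$ everywhere, (4.6) yields
$$
|s|\ge4\ell\ \Longrightarrow\ |\bar B|\le C\varepsilon^3,\qquad s=0\ \Longrightarrow\ \bar B\le-c\varepsilon^2.
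$$
All the remaining assertions thus follow from the formula
$$
\tau=s+\lambda(1+\bar B)+O(\ell), \tag{4.12}
$$
which we now prove.

*3) A test field.* Define $b_i=\beta_ie_r=(-\Delta)^{-1}(\ell^{-1}m_ie_r)$. The source has zero mean in $\mathbb R^3$. Hence, outside $U_i$,
$$
|b_i|\le C(1+|\xi|)^{-2},\qquad|\nabla b_i|\le C(1+|\xi|)^{-3}.
$$
Near $U_i$, the Newtonian potential gives $|\beta_i|\le C(1+|\log d_i|)$, and
$$
\Big(-\partial_x^2-\partial_r^2+\frac3{4r^2}\Big)(\sqrt r\,\beta_i)=\sqrt r\,\ell^{-1}m_i.
$$
Let $\Gamma_i$ be the planar convolution of $\ell^{-1}m_i$ with $-\frac1{2\pi}\log|P|$. The zeroth-order term above is bounded in $L^4$ near $U_i$. The logarithmic potential of $(\sqrt r-\sqrt{r_i})\ell^{-1}m_i$ is bounded in $C^1$ there. By interior estimates, $\sqrt r\,\beta_i-\sqrt{r_i}\,\Gamma_i$ is bounded in $C^1(U_i)$. Since $\Gamma_i$ is radial about $P_i$, we conclude that
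$$
\beta_i=\frac1{2\pi}\log\frac1\ell+O(1)\quad\text{on }D_i, \tag{4.13}
$$
$$
|\nabla b_i|\le\frac C{d_i},\qquad|\nabla\cdot b_i|\le C\frac{|r-r_i|}{d_i^2}+C(1+|\log d_i|)\quad\text{on }U_i. \tag{4.14}
$$

Test the momentum equation with $b=\beta e_r=b_2-b_1$. Writing $p=-v_1+E$, where $E=B-|v|^2/2$, we obtain
$$
\iint(v_1\nabla\cdot b-v_2\beta_x)\,r=\iint f_2\beta\,r+\mathcal E,\qquad\mathcal E=\iint\big(v_2\,v\cdot\nabla\beta+E\,\nabla\cdot b\big)\,r. \tag{4.15}
$$
Put $\phi=\psi-r^2/2$, which vanishes on the axis. The left-hand side of (4.15) equals
$$
\iint(\phi_r\nabla\cdot b+\phi_x\beta_x)=-\iint\phi\,(\Delta b)\cdot e_r=\ell^{-1}\iint\phi\,(m_2-m_1)=s-\tau+O(\ell).
$$
In both integrations by parts, a cutoff at radius $R$ produces an error bounded by $CR^{-3}\int_{|\xi|<2R}(|v|+|p|)$. This tends to zero because $|v|+|p|\le C|W|+C\mathbf 1_\Sigma$ and $W\in L^2$.

By (4.10), (4.11), (4.13) and $\log(1/\ell)=\varepsilon^{-6}$,
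$$
\iint f_2\beta\,r=-\lambda(1+\bar B)+O(\ell).
$$
It remains to show that $\mathcal E=O(\ell)$.

*4) The quadratic error.* Outside $\Sigma$, the expression in parentheses in $\mathcal E$ is bounded by $C|W|^2|\nabla b|$. By (4.8), (4.14) and $\|1/d_i\|_{L^3(U_i)}\le C\ell^{-1/3}$, this region contributes $O(\ell)$. So does $\Sigma\setminus(U_1\cup U_2)$, by the decay of $\nabla b$ and the thinness of $\Sigma$.

In $\Sigma\cap U_i$ we have $|v|+|E|\le C\varepsilon^2$ and $|v_2|\le C(\varepsilon^4+\ell/d_i)$. The first term of $\mathcal E$ contributes at most
$$
C\varepsilon^2\ell\int_{-1}^1\Big(\frac{\varepsilon^4}{\ell+|x|}+\frac{\ell}{(\ell+|x|)^2}\Big)dx\le C\ell.
$$
For the second term, consider a streamline $r=\varrho(x)$ in $\Sigma$ and put $a=|\varrho(x_i)-r_i|$. For $|x-x_i|\le1/4$, the slope bounds give $d_i\ge c(\ell+a+|x-x_i|)$ and, by (4.9),
$$
|\varrho(x)-r_i|\le a+C\varepsilon^4|x-x_i|+C\ell\log(1+|x-x_i|/\ell).
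$$
By (4.14), the integral of $|\nabla\cdot b|\,dx$ over the part of this streamline in $U_i$ is at most $C+C\varepsilon^4\log(1/\ell)$. Integrating over $\psi(\Sigma)$ and using $|E|\le C\varepsilon^2$ gives a contribution at most $C\ell(1+\varepsilon^6\log(1/\ell))=O(\ell)$. This proves (4.12). ∎

## 5. Estimates for small viscosity

We now fix a small $\varepsilon$ and let $\nu$ tend to zero. Constants $C_\ell$ may depend on $\varepsilon$, but not on $\nu,t,\tau$.

**Proposition 5.1.** *There are constants $C_0,c_0>0$, independent of $\varepsilon$, with the following property. For sufficiently small $\nu$, every axisymmetric flow for $M_{t,\tau}$ with $\|v\|_\infty\le\eta$ satisfies $\|v\|_\infty<\eta/2$. If $t=1$, it also satisfies $|\tau-s|<1/16$ and*
$$
|s|\ge4\ell\ \Longrightarrow\ |\tau-s-\lambda|<C_0\ell,\qquad\quad s=0\ \Longrightarrow\ \tau<\lambda-c_0\ell/\varepsilon. \tag{5.1}
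$$

**Proof.** Assume $\nu\le\ell$. After rescaling lengths by $\nu$, the viscosity is one, the velocity is bounded, and the medium has bounded derivatives. Interior estimates give
$$
\nu\|\nabla u\|_\infty+\nu^2\|\nabla^2u\|_\infty\le C. \tag{5.2}
$$
The energy identity gives $\nu\|\nabla u\|_2^2\le C$.

*1) Vorticity on cross-sections.* The smooth function $\Omega=\omega/r$ tends to zero at infinity and solves
$$
u\cdot\nabla\Omega-\nu\Big(\partial_x^2+\partial_r^2+\frac3r\partial_r\Big)\Omega=\frac{F}{r},\qquad F=\partial_xf_2-\partial_rf_1. \tag{5.3}
$$
Let $H\ge0$ be a smooth convex function vanishing near $0$. Then $I(x)=\int_0^\infty H(\Omega)\,r\,dr$ has compact support. Multiply (5.3) by $rH'(\Omega)$ and integrate over $\{x'<x\}$. The term containing $H''$ and the axis term $2\nu H(\Omega(x',0))$ are nonnegative. Since $u_1\ge1/2$,
$$
\tfrac12I(x)-\nu I'(x)\le\iint_{x'<x}|H'(\Omega)|\,|F|. \tag{5.4}
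$$
We evaluate this at a maximum of $I$ and let $H$ approximate $|\cdot|^q$. For $q=1,4$ this gives
$$
\sup_x\int_0^\infty|\Omega|^q\,r\,dr\le2q\iint|\Omega|^{q-1}|F|. \tag{5.5}
$$

Let $D=D_1\cup D_2$, and let $D^*$ be the union of the concentric discs of radius $2\ell$. From (5.5) with $q=4$ we get $\|\omega\|_{L^4(D^*)}\le C\ell\|F\|_{L^4(D)}$. On the other hand, (4.1) and the planar interior div–curl estimate give
$$
\ell\|F\|_{L^4(D)}\le C\varepsilon^2\big(\ell^{-1/2}+\|\nabla u\|_{L^4(D)}\big)\le C\varepsilon^2\big(\ell^{-1/2}+\|\omega\|_{L^4(D^*)}\big).
$$
Absorbing the last term, we find $\|F\|_{L^4(D)}\le C\varepsilon^2\ell^{-3/2}$, and hence $\iint|F|\le C\varepsilon^2$. Thus
$$
\sup_x\int_0^\infty|\omega|\,dr\le C\varepsilon^2,\qquad\sup_x\int_0^\infty\Omega^4\,r\,dr\le C_\ell. \tag{5.6}
$$
For $x\le-3/2$ the right-hand side of (5.4) vanishes. It follows that $\int|\omega|\,dr\le C\exp(-1/(4\nu))$ for $x\le-2$.

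*2) The Bernoulli function.* We have $B_r=-u_1\omega+\nu\omega_x+f_2$, and $B\to0$ at infinity. Also $|\nabla B|\le C/\nu$ by (5.2). Average the identity over $[x-\delta,x]$ and integrate from $r$ to infinity to get
$$
|B(x,r)|\le C\Big(1+\frac\nu\delta\Big)\sup_{x'\le x}\int|\omega|\,dr+\sup_{x'\le x}\int|f_2|\,dr+\frac{C\delta}\nu.
$$
The choices $\delta=\varepsilon\nu$ and $\delta=\nu^2$ give, respectively,
$$
\|B\|_\infty\le C\varepsilon,\qquad\sup_{x\le-2}|B|\le C\nu. \tag{5.7}
$$

*3) The viscous term.* If $|\omega(P)|=a$ at a point of $D$, then (5.2) gives $|\omega|\ge a/2$ on a disc of radius $ca\nu^2$. By (5.6), $a^6\nu^4\le C_\ell$. Inequality (5.4) shows that the maximum of $|\Omega|$ is attained in $D$: take $H$ vanishing exactly on $\{|\cdot|\le\max_D|\Omega|\}$. Hence $\|\Omega\|_\infty\le C_\ell\nu^{-2/3}$.

Now multiply (5.3) by $r\psi H'(\Omega)$ and let $H$ approximate $\frac12|\cdot|^2$. Since $u\cdot\nabla\psi=0$ and $\psi_{xx}+\psi_{rr}-\psi_r/r=-r\omega$, we obtain
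$$
\nu\iint\psi|\nabla\Omega|^2r\le\frac\nu2\|\Omega\|_\infty\iint\omega^2r+\iint\psi|\Omega||F|\le C_\ell\nu^{-2/3}.
$$
We have $\psi\ge cr^2$ and $|\Delta u|\le r|\nabla\Omega|+2|\Omega|$. Hardy's inequality gives $\|\Omega\|_2\le C\|r\nabla\Omega\|_2$. Together with (5.2), these imply
$$
\|\nu\Delta u\|_2^2\le C_\ell\nu^{1/3},\qquad\|\nu\Delta u\|_{7/3}\le C_\ell.
$$
Applying (4.2) with $g=f+\nu\Delta u$, we conclude that
$$
\|W\|_6+\|\nabla W\|_2+\|\nabla W\|_{7/3}\le C_\ell. \tag{5.8}
$$

*4) Passage to the limit.* Consider any sequence of such flows with $\nu_n\to0$ and $(t_n,\tau_n)\to(t,\tau)$. By (5.6), $u_n$ is bounded in $W^{1,4}_{\rm loc}$, so a subsequence converges locally uniformly. By (5.7) and (5.8), the limit satisfies all the assumptions of Proposition 4.1. The assertions about $s$ follow by contradiction, with $C_0$ larger and $c_0$ smaller than the constants in that proposition.

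It remains to prove $\limsup|v_n(\xi_n)|\le C\varepsilon$ for any sequence of points $\xi_n$, with coordinates $(x_n,r_n)$. After passing to a subsequence, there are three cases.

- If $\xi_n$ is bounded, Proposition 4.1 applies.
- If $r_n$ is bounded and $|x_n|\to\infty$, translate by $x_n$. The same compactness gives an Euler solution with $f=0$. Then $W=0$ by (4.2), and $|v|\le C\varepsilon$ by (4.7) and (5.7).
- If $r_n\to\infty$, axisymmetry and (5.8) imply that $(p_n,\sigma_n)$ tends to zero in $W^{1,7/3}$ of the planar unit disc about $(x_n,r_n)$. Morrey's inequality gives $W_n(\xi_n)\to0$, and we again use (4.7) and (5.7).

Since $C\varepsilon<\eta/2$, the proof is complete. ∎

## 6. A symmetric porous medium with many lifts

From now on $\varepsilon$ and $\nu$ are fixed as in Proposition 5.1. We use the following theorem [4, Theorem 9.1.1].

**Theorem 6.1 (Dancer, Buffoni–Toland).** *Let $\mathcal F:\mathbb R\times\mathcal X\to\mathcal Y$ be a real-analytic map between Banach spaces with $\mathcal F(\mu,0)=0$. Assume that $\partial_w\mathcal F$ is Fredholm of index zero at every zero, and that closed bounded sets of zeros are compact. Assume that at $(0,0)$ the kernel is one-dimensional, the Crandall–Rabinowitz transversality condition holds, and $\mu$ is not constant on the bifurcating curve.*

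*Then each half of this curve extends to a continuous curve of zeros $(\mu(\theta),w(\theta))$, $\theta\ge0$, that has a real-analytic reparametrization near each point. The parameters $\theta$ at which $\partial_w\mathcal F$ is not invertible have no accumulation point. The curve is either unbounded or periodic. If it passes twice through a point where $\partial_w\mathcal F$ is invertible, then it is periodic and the two parameters differ by a multiple of the least period.*

**Proposition 6.2.** *There is an admissible medium with two nondegenerate flows having different lifts.*

**Proof.** *1) A polynomial path.* For $\mu\in[0,\frac12]$ put $(t,\tau)=(2\mu,-\frac18)$. For $\mu\in[\frac12,1]$ put $t=1$ and let $\tau$ increase affinely from $-\frac18$ to $\frac18$.

Let $M_\mu$ be a Bernstein polynomial of the path $\mu\mapsto M_{t,\tau}$. Then $M_0=0$. For $\mu\in[0,1]$, $M_\mu$ is a convex combination of the media (4.1), so it is admissible and axisymmetric.

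If the degree is large enough, the conclusions of Proposition 5.1 hold for $M_\mu$, with $t$, $\tau$ and $P_1$ determined by $\mu$. Otherwise Lemma 3.3 would give, as the degree tends to infinity, a flow violating that proposition.

*2) Continuation.* Apply Theorem 6.1 to
$$
\mathcal F\big(\mu,(v,a)\big)=\big(\mathcal N(v,M_a),\ a(a-\mu)\big),\qquad(v,a)\in X\times\mathbb R.
$$
Since $\partial_v\mathcal N(0,0)=\mathcal O$ is invertible, the kernel and transversality conditions hold. The local curve is $a=\mu$, $v=v(\mu)$, where $v(\mu)$ is given by the implicit function theorem. Compactness follows from Lemma 3.3.

We follow the half with $\mu>0$. Near its start, $a=\mu$, and $v$ is invariant under all orthogonal maps of the $(y,z)$-plane, by local uniqueness. Both properties propagate by analyticity. The curve therefore consists of axisymmetric zeros of $\mathcal N(\cdot,M_\mu)$ without swirl.

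We claim that the curve reaches $\mu=1$ before returning to $\mu=0$. It cannot stay in $0<\mu<1$, since it would then be neither unbounded (Lemma 3.3) nor periodic. Suppose it first returns to $\mu=0$ at $\theta_0>0$. The only flow for $M=0$ is $v=0$, so just before $\theta_0$ the curve revisits nondegenerate points of the local curve. It is then periodic with a period smaller than $\theta_0$, which contradicts the choice of $\theta_0$. This proves the claim.

Up to the first time that $\mu=1$, the norm $\|v\|_\infty$ is continuous and starts from zero. By Step 1 it stays below $\eta/2$.

*3) The fold.* Consider the last part of this arc, on which $\mu$ passes from $\frac12$ to $1$ within $[\frac12,1]$. Along it, $s$ passes continuously from below $-1/16$ to above $1/16$. Let $\theta_1$ be the first parameter with $s=-4\ell$, and $\theta_2$ the last with $s=0$. By (5.1),
$$
\tau(\theta_1)>\lambda-(C_0+4)\ell,\qquad\tau(\theta_2)<\lambda-c_0\ell/\varepsilon.
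$$
Hence every $\tau\in\big(\lambda-c_0\ell/\varepsilon,\ \lambda-c_0\ell/(2\varepsilon)\big)$ is attained both before $\theta_1$ and after $\theta_2$. Only finitely many points of the arc are degenerate. We thus obtain one medium $M$ with two nondegenerate flows $u^j=e+v^j$ such that, by (5.1),
$$
s^1<-c_0\ell/(4\varepsilon),\qquad s^2>0. \tag{6.1}
$$

*4) The two velocities are not parallel.* Both are real-analytic in the connected open set $U\subset\mathbb R^3$ obtained by removing the rings $\{|x-x_i|\le\ell,\ 3/4\le r\le3/2\}$.

Suppose that $u^1\times u^2\equiv0$ in $U$. Then the two streamlines issuing from $(-1+2\ell,r_1)$ reach the same point $(-2\ell,\varrho)$. Consequently
$$
s^j=\int_\varrho^1r\,u^j_1(-2\ell,r)\,dr+O(\ell),\qquad j=1,2.
$$
Since $9/10\le u_1^j\le11/10$, the inequality $s^2>0$ implies $s^1\ge-C\ell$. This contradicts (6.1) for small $\varepsilon$. By analyticity, $u^1\times u^2\ne0$ almost everywhere in $U$.

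*5) Separating the lifts.* Both lifts vanish by axisymmetry. Perturb $M$ to the admissible medium $M+\delta\rho A$, where $\delta\ge0$, $0\le\rho\in C_c^\infty$, and $A$ is a constant symmetric matrix with $\|A-I\|\le\kappa$. Both flows persist and remain nondegenerate for small $\delta$. Their derivatives at $\delta=0$ are $\dot v^j=-\partial_v\mathcal N(v^j,M)^{-1}(\rho Au^j)$.

The functional $g\mapsto-\int e_z\cdot M\,\partial_v\mathcal N(v^j,M)^{-1}g$ is bounded on $V'$, so it is represented by some $w^j\in V$. The derivatives of the lifts are therefore
$$
\int\rho\,Au^j\cdot Z^j,\qquad Z^j=e_z+w^j.
$$
If they agreed for all $\rho$ and $A$, then at almost every point we would have
$$
(u^1\cdot k)(Z^1\cdot k)=(u^2\cdot k)(Z^2\cdot k)\qquad\forall k\in\mathbb R^3.
$$
Since $w^j\in L^6$, we can choose such a point in $U$ with $|w^1|,|w^2|<1/10$ and $u^1\times u^2\ne0$. By unique factorization of polynomials, $u^1$ is parallel to $u^2$ or to $Z^2$. The first alternative is excluded by our choice of point. The second is impossible because $|u^1-e|<1/10$ and $|Z^2-e_z|<1/10$. Hence some small perturbation separates the lifts. ∎

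**Proposition 6.3.** *For every $N$ there is an admissible medium, invariant under the reflection $z\mapsto-z$ and vanishing near $\{z=0\}$, that has $N$ nondegenerate flows with distinct positive lifts.*

**Proof.** Let $\ell_*>0$ be the difference between the two lifts in Proposition 6.2. Translate that medium by $(0,0,jn)$ for $j=1,\dots,N$, and add the mirror images. Call these $2N$ media $M_{i,n}$. For each, choose one of its two translated or reflected flows $v_{i,n}$, the choice being independent of $n$. Put $M_n=\sum_iM_{i,n}$ and $\bar v_n=\sum_iv_{i,n}$.

For $i\ne j$ we have $v_{i,n}\otimes v_{j,n}\to0$ in $L^2$ and $M_{i,n}v_{j,n}\to0$ in $L^{6/5}$ as $n\to\infty$. Hence $\mathcal N(\bar v_n,M_n)\to0$ in $V'$.

The linearization at $\bar v_n$ is $\mathcal O+\sum_i\mathcal C_{i,n}$, where each $\mathcal C_{i,n}$ is a translate of a fixed compact operator $\mathcal C_i$ and $\mathcal O+\mathcal C_i$ is invertible. It has a uniformly bounded inverse for large $n$. Indeed, suppose that $\|w_n\|_X=1$ and the images of $w_n$ tend to zero. After translating the $i$-th copy back to the origin, any weak limit of $w_n$ lies in the kernel of $\mathcal O+\mathcal C_i$ and so vanishes. Thus $\mathcal C_{i,n}w_n\to0$ for every $i$. Then $\mathcal Ow_n\to0$, a contradiction.

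The contraction principle gives nondegenerate flows $\bar v_n+o(1)$ in $X$. Their lifts converge to the sum of the individual lifts. Since reflection reverses the lift, suitable choices give the limits $\ell_*,2\ell_*,\dots,N\ell_*$. It suffices to take $n$ large. ∎

## 7. From porous media to solid obstacles

**Proposition 7.1.** *Let $M\not\equiv0$ be admissible, reflection invariant, and zero near $\{z=0\}$.*

*(i) There are symmetric finite unions $K_n$ of disjoint spheroids, not meeting $\{z=0\}$, such that $(K_n,0)$ converges to $(\emptyset,M)$.*

*(ii) For every such union $K'$ there are smooth symmetric sets $K'_n$, diffeomorphic to a closed ball, such that $(K'_n,0)$ converges to $(K',0)$.*

**Proof.** By Lemma 3.1, it suffices in each case to show that every weak limit $v$ of $v_n=S_nG$ solves the limiting problem (3.2) for smooth compactly supported test fields.

(i) We use the method of oscillating test functions [1, 5]. Write $M$ in $\{z>0\}$ as in (3.4), and divide this half-space into cubes of side $\delta=1/n$. In each cube and for each $j$, choose a point $\xi_0$, in such a way that all the balls $\{|\xi-\xi_0|<2c\delta\}$ are disjoint and contained in their cubes. At $\xi_0$ place the spheroid corresponding to $\mathsf R_j$, dilated by the factor
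$$
a=\rho_j(\xi_0)\delta^3/\nu,
$$
omitting it if $a=0$. Let $K_n$ consist of these particles and their mirror images.

Fix a solenoidal $\varphi\in C_c^\infty(\mathbb R^3)$. For each particle let $(U,\pi)$ be the decaying exterior Stokes solution with unit viscosity, with $U=\varphi(\xi_0)$ on the particle. It carries the force $a\mathsf R_j\varphi(\xi_0)$ and has Dirichlet integral $O(a)$. In the annulus $c\delta<|\xi-\xi_0|<2c\delta$ it satisfies
$$
\nabla^kU=O(a\delta^{-1-k}),\qquad\nabla^k\pi=O(a\delta^{-2-k}).
$$
Since $U$ has zero flux, it is a curl in this annulus. Cutting off its vector potential and $\pi$ there gives a compactly supported pair $(w,\tilde\pi)$ with $\nabla\cdot w=0$.

Outside the particle we have $-\Delta w+\nabla\tilde\pi=-g$. The field $g$ is supported in the annulus and satisfies $|g|\le Ca\delta^{-3}\le C$. The balance of forces gives $\int g=a\mathsf R_j\varphi(\xi_0)$. Since $u_n=e+v_n$ is solenoidal and vanishes on the particle,
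$$
\int\nabla u_n:\nabla w=-\int g\cdot u_n.
$$

Choose also a solenoidal $w'$, supported in a ball of radius $Ca$ and equal to $\varphi-\varphi(\xi_0)$ on the particle, with $\|\nabla w'\|_2^2\le Ca^3$. Summing over the particles, set
$$
\varphi_n=\varphi-\sum w-\sum w'\in V_{K_n}.
$$
We have $\sum a\le C$ and $\|w\|_2\le C\delta\|\nabla w\|_2$. Hence $\varphi_n\to\varphi$ weakly in $H^1$ and strongly in $L^2$, while $\sum w'\to0$ in $H^1$. Moreover, $\nu\sum g\to M\varphi$ weakly in $L^2$, by convergence of Riemann sums. As $u_n\to e+v$ in $L^2_{\rm loc}$, we obtain
$$
\nu\int\nabla v_n:\nabla\varphi_n\longrightarrow\nu\int\nabla v:\nabla\varphi+\int M(e+v)\cdot\varphi.
$$
The other terms of (3.2) pass to the limit directly.

(ii) Join the spheroids in $\{z>0\}$ into a chain by disjoint smooth arcs that meet them only at their endpoints, transversally. Reflect this chain, and join the two chains by one symmetric arc crossing $\{z=0\}$ orthogonally. Let $\gamma$ be the union of the arcs. The chain $K'\cup\gamma$ has smooth symmetric closed neighborhoods $K'_n$ that shrink to it and are diffeomorphic to a ball. Since $K'\subset K_n'$, the weak limit $v$ equals $-e$ on $K'$.

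Let $\varphi\in C_c^\infty(\mathbb R^3\setminus K')$ be solenoidal, and write $\varphi=\operatorname{curl}A$. Near each spheroid, $A$ is the gradient of a function determined up to a constant. The chain has no cycles, so these constants can be matched by integrating $A$ along the arcs. The resulting function extends smoothly to one whose gradient equals $A$ on $\gamma$. Subtracting this gradient, we may assume that $A=0$ near $K'$ and on $\gamma$.

Put $d=\operatorname{dist}(\cdot,\gamma)$. Let $\zeta_\delta$ be a fixed smooth function of $\log d/\log\delta$, equal to $0$ for $d<\delta^2$ and to $1$ for $d>\delta$. Set $\varphi_\delta=\operatorname{curl}(\zeta_\delta A)$. Since $|A|\le Cd$ near $\gamma$,
$$
|\nabla(\varphi_\delta-\varphi)|\le C\,\mathbf 1_{\{d<\delta\}}+\frac{C}{d\,|\log\delta|}\mathbf 1_{\{\delta^2<d<\delta\}}.
$$
Thus $\varphi_\delta\to\varphi$ in $V$. For fixed $\delta$, the field $\varphi_\delta$ belongs to $V_{K'_n}$ for large $n$. Letting $n\to\infty$ and then $\delta\to0$ in (3.2) completes the proof. ∎

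## 8. Proof of Theorem 2.1

**The whole space.** Take the medium and the $N$ flows of Proposition 6.3. By Proposition 7.1(i) and Lemma 3.2, some symmetric union of spheroids has $N$ nondegenerate flows with distinct positive lifts. By Proposition 7.1(ii) and the same lemma, so does a smooth symmetric body $K$ diffeomorphic to a ball.

The implicit function theorem continues these flows to an open interval $J$ of viscosities, preserving nondegeneracy and (2.2). By regularity for the Stokes system, they are smooth up to $\partial K$ and tend to $e$ at infinity. This proves (i).

**Large cubes.** Fix $\nu\in J$ and one of these flows $v$. We use Babenko's theorem [3], [11, Chapter X]: every weak solution of the exterior problem (1.1) with $u-e\in V$ satisfies $u-e\in L^q$ for all $q>2$. In particular $v\in L^3$. Moreover, every such solution belongs to $X$, by the proof of Lemma 3.1.

Solenoidal test fields are dense in $X\cap L^3$, as one sees by truncating the frequencies and then cutting off a vector potential. Choose such fields $\varphi_L\to v$ supported in $Q_L=(-L,L)^3$, and set $v_L=v-\Pi v+\Pi\varphi_L$. For large $L$, the field $v_L$ is supported in $Q_L$ and equals $-e$ on $K$. Also,
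$$
v_L\to v\ \text{ in }X\cap L^3,\qquad\rho_L:=\mathcal Ov_L+\nabla\cdot(v_L\otimes v_L)\to0\ \text{ in }V_K'.
$$
Let $V_L$ be the space of solenoidal fields in $H_0^1(Q_L\setminus K)$. For $t\in[0,1]$ consider
$$
\mathcal Ow+\nabla\cdot\big(v_L\otimes w+w\otimes v_L+t\,w\otimes w\big)+t\rho_L=0\ \text{ in }V_L',\qquad w\in V_L. \tag{8.1}
$$
We claim that, for every small $\delta>0$ and all large $L$, there is no solution with $\|\nabla w\|_2=\delta$.

Otherwise there are such solutions with $L\to\infty$, $t_L\to t$ and $w_L\rightharpoonup w$ in $V_K$. We first show that $w=0$.

- If $t=0$, then $w$ solves the linearized equation. Since $v\otimes w\in L^2$, the proof of Lemma 3.1 gives $w\in X$. Nondegeneracy gives $w=0$.
- If $t>0$, then $\tilde v=v+tw$ solves the exterior problem, so $\tilde v\in X$. Lemma 3.1 and (3.1) give $\|\tilde v\|_X\le C(1+\|\tilde v\|_X^{1/2})$, uniformly for $\delta\le1$. Hence $\|tw\|_4\le C\delta^{3/4}$ by (3.1). A nondegenerate flow is isolated in $L^4$, so $w=0$ for small $\delta$.

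Since $v_L\to v$ in $L^3$ and $w_L\rightharpoonup0$ in $V$, we have $v_L\otimes w_L\to0$ in $L^2$. Testing (8.1) with $w_L$ now gives
$$
\nu\delta^2=\int(w_L\cdot\nabla)w_L\cdot v_L-t_L\langle\rho_L,w_L\rangle\longrightarrow0.
$$
This contradiction proves the claim.

After inverting the Stokes operator, (8.1) is a compact perturbation of the identity on $V_L$. At $t=0$ it is linear and injective, so its Leray–Schauder degree on $\{\|\nabla w\|_2<\delta\}$ is $\pm1$. There is therefore a solution in this ball at $t=1$.

The field $u=e+v_L+w$ solves (1.1) in $Q_L\setminus K$. By (3.3), its lift is arbitrarily close to that of $e+v$ when $\delta$ is small and $L$ is large. Applying this to each of the $N$ flows proves (ii). Finally, reflection in $\{z=0\}$ preserves (1.1) and reverses the lift. ∎

## References

[1] G. Allaire, Homogenization of the Navier–Stokes equations in open sets perforated with tiny holes I, *Arch. Rational Mech. Anal.* 113 (1991).

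[2] G. Arioli, F. Gazzola, H. Koch, Uniqueness and bifurcation branches for planar steady Navier–Stokes equations under Navier boundary conditions, *J. Math. Fluid Mech.* 23 (2021).

[3] K. I. Babenko, On stationary solutions of the problem of flow past a body of a viscous incompressible fluid, *Math. USSR Sb.* 20 (1973).

[4] B. Buffoni, J. Toland, *Analytic Theory of Global Bifurcation*, Princeton University Press, 2003.

[5] D. Cioranescu, F. Murat, Un terme étrange venu d'ailleurs, *Collège de France Seminar* II–III, Pitman, 1982.

[6] E. N. Dancer, Global structure of the solutions of non-linear real analytic eigenvalue problems, *Proc. London Math. Soc.* 27 (1973).

[7] E. N. Dancer, The effect of domain shape on the number of positive solutions of certain nonlinear equations, *J. Differential Equations* 74 (1988).

[8] R. Finn, Mathematical questions relating to viscous fluid flow in an exterior domain, *Rocky Mountain J. Math.* 3 (1973).

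[9] I. Fragalà, F. Gazzola, G. Sperone, Solenoidal extensions in domains with obstacles: explicit bounds and applications to Navier–Stokes equations, arXiv:2006.11018.

[10] G. P. Galdi, Further properties of steady-state solutions to the Navier–Stokes problem past a three-dimensional obstacle, *J. Math. Phys.* 48 (2007).

[11] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations: Steady-State Problems*, 2nd ed., Springer, 2011.

[12] G. P. Galdi, A time-periodic bifurcation theorem and its application to Navier–Stokes flow past an obstacle, arXiv:1507.07903.

[13] F. Gazzola, G. Sperone, Steady Navier–Stokes equations in planar domains with obstacle and explicit bounds for unique solvability, *Arch. Ration. Mech. Anal.* 238 (2020).

[14] F. Gazzola, G. Sperone, T. Weth, A connection between symmetry breaking for Sobolev minimizers and stationary Navier–Stokes flows past a circular obstacle, arXiv:2112.14122.

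[15] Z. Guo, M. Hillairet, Extension of Hamel paradox for the 2D exterior Navier–Stokes problem, arXiv:2412.17399.

[16] M. Hillairet, A. Moussa, F. Sueur, On the effect of polydispersity and rotation on the Brinkman force induced by a cloud of particles on a viscous incompressible flow, *Kinet. Relat. Models* 12 (2019).

[17] J. Leray, Étude de diverses équations intégrales non linéaires et de quelques problèmes que pose l'hydrodynamique, *J. Math. Pures Appl.* 12 (1933).

[18] W. Velte, Stabilität und Verzweigung stationärer Lösungen der Navier–Stokesschen Gleichungen beim Taylorproblem, *Arch. Rational Mech. Anal.* 22 (1966).

[19] V. I. Yudovich, An example of loss of stability and generation of a secondary flow in a closed vessel, *Math. USSR Sb.* 3 (1967).
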